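\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Aexp}{\mathfrak{A}_{\exp}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\wt}{\operatorname{wt}}

\title[Stability without Periodic Order]{Stability of Gapped Ground State Phases\\
without Periodic Order in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a translation invariant nearest-neighbor interaction on $\Z^2$ with the
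following property. After any sufficiently weak translation invariant quantum
perturbation, of finite range or exponentially decaying, the system has uncountably many
pure gapped ground states and no pure periodic ground state. Quasicrystalline order
therefore occupies an open set of Hamiltonians. The proof combines a gap stability
theorem, in which local topological quantum order is replaced by a condition on spatial
averages, with a construction of aperiodic tile sets that satisfy this condition. We also
show that periodicity of a gapped phase is undecidable, even if one is given a radius
within which the phase is stable.
\end{abstract}

\maketitle

\section{Introduction}

Stability of the spectral gap is what turns a single model into a phase, that is, into an
open set of Hamiltonians. The standard stability theorems cover two situations. In the
first, the ground states are locally indistinguishable. This is the condition of local
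topological quantum order (LTQO) \cite{BHM,MZ,NSYbulk}, under which Moon and Nachtergaele
proved stability for spin and fermion chains with open boundaries \cite{MN}. In the
second, there are finitely many periodic ground states, or finitely many sectors related
by a symmetry \cite{BKU,DFF,NSY2}. This leaves open whether a stable, translation
invariant gapped phase can break translation symmetry completely, as a quasicrystal does.

Aperiodic tilings give finite-range classical interactions on $\Z^2$ without periodic
ground state configurations \cite{Berger,Robinson,Radin}. Their stability is an old
problem. A long segment of a fault line in a tiling can often be changed at the price of
two mismatches, while a weak perturbation gains energy in proportion to the length of the
segment. Models based on Robinson's tiles are indeed unstable \cite{MR,GQS}. The closest
earlier result is due to Mi\c{e}kisz \cite{Miekisz}, who gave a stability criterion and
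classical models that are stable under perturbations of the two-body potentials. To our
knowledge, no finite-range example was known to withstand classical perturbations of
arbitrary range, or quantum perturbations. In one dimension, classical finite-range models
always have a periodic ground state \cite{RS}, and periodicity is generic for
exponentially decaying interactions \cite{Contreras}.

We prove that stable gapped quasicrystals exist on $\Z^2$. Their ground states are locally
distinguishable, so LTQO fails. It suffices, however, that each local observable has
exactly the same \emph{average} over certain large squares in every ground state. The
main work is to prove stability under this weaker condition and to realize the condition
by nearest-neighbor rules.

The construction also bears on undecidability. Since the work of Cubitt, P\'erez-Garc\'ia
and Wolf \cite{CPW}, it has been asked whether undecidable behavior of spin systems can
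survive perturbations. Recent papers show that particular constructions do not
\cite{CL,Xu}. We obtain a property of gapped phases that remains undecidable on balls of
interactions of known radius. Without perturbations, this is a variant of the periodic
domino problem \cite{GK}.

Several ingredients come from earlier work. Iterated conjugation to a relatively bounded
perturbation is the strategy of Bravyi, Hastings and Michalakis \cite{BHM}, and the
filtered time evolution is that of Hastings and Wen \cite{HW}. Our averaging condition is
a local and quantitative form of the exact regularity of tiling spaces \cite{BBJS}, and it
plays the role of the criterion in \cite{Miekisz}. The self-referential tile sets are
those of Durand, Romashchenko and Shen \cite{DRS}. The new step in the construction,
Lemma \ref{lem:equal}, is similar in spirit to the masking of circuits in cryptography
\cite{ISW}.

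\section{Setting and Main Result}

\subsection{Notations}

We use the sup-norm on $\Z^2$, and write $B_r(x)$ for the ball of radius $r$ about $x$ and
$B_r=B_r(0)$. Each site carries the Hilbert space $\ell^2(\cT)$, where $\cT$ is a finite
set. The local algebras are denoted by $\A_\Lambda$, the quasi-local algebra by $\A$, and
the translation automorphisms by $T_x$.

Diagonal observables are identified with functions of the configuration
$\xi\in\cT^{\Z^2}$. Each $\xi$ defines a pure product state $\omega_\xi$. Its GNS space
has an orthonormal basis of configurations that differ from $\xi$ at finitely many sites,
and $\Omega_\xi$ is the vector corresponding to $\xi$. For a probability measure $m$ on
configurations, let $\omega_m=\int\omega_\xi\,dm(\xi)$. A state, measure or configuration
is \emph{periodic} if it is invariant under a finite-index subgroup of $\Z^2$.

For $0<\mu\le1$ and $\Phi\in\A$, set
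\begin{equation}\label{eq:norm}
\norm{\Phi}_\mu=\inf\Big\{\sum_{r\ge1}(2r+1)^4e^{\mu r}\norm{\Phi_r}\ :\
\Phi=\sum_{r\ge1}\Phi_r,\ \Phi_r\in\A_{B_r}\Big\}.
\end{equation}
Let $\Aexp$ be the set of $\Phi$ for which this is finite for some $\mu$. We regard a
self-adjoint $\Phi\in\Aexp$ as the translation invariant interaction with formal
Hamiltonian $\sum_xT_x\Phi$. It defines a derivation and a dynamics,
\[
\delta_\Phi(A)=\sum_{x\in\Z^2}i[T_x\Phi,A],\qquad \tau^\Phi_t=e^{t\delta_\Phi}.
\]
The estimates we need for these maps are in the Appendix. A state $\omega$ is a
\emph{ground state of $\Phi$ with gap $\gamma$} if
\begin{equation}\label{eq:gap}
-i\,\omega(A^*\delta_\Phi(A))\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big)
\end{equation}
for all local $A$. The case $\gamma=0$ defines a ground state. For $\gamma>0$,
\eqref{eq:gap} says that the GNS Hamiltonian has $0$ as a simple eigenvalue and all its
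other spectrum in $[\gamma,\infty)$.

Write $\Phi\simeq\Psi$ if $\delta_\Phi=\delta_\Psi$ and $\omega(\Phi-\Psi)$ has the same
value in all translation invariant states $\omega$. This relation is compatible with sums,
with limits in $\norm{\cdot}_\mu$, and with the automorphisms $\tau^G_t$ for self-adjoint
$G\in\Aexp$. Clearly $T_x\Phi\simeq\Phi$ and $1\simeq0$. Translating each commutator gives
\begin{equation}\label{eq:swap}
\delta_\Phi(\Psi)\simeq-\delta_\Psi(\Phi).
\end{equation}

\subsection{Assumptions}

We take $\cT$ to be a set of \emph{tiles}. A tile is a quadruple of colors, one for each
side of a unit square. An \emph{error} of a configuration is a nearest-neighbor bond whose
two tiles show different colors on their common side. Let $X$ be the set of configurations
without errors, called \emph{tilings}.

The unperturbed interaction is the diagonal observable $h\in\A_{B_1}$ that counts the
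errors on the bonds $\{0,e_1\}$ and $\{0,e_2\}$. It is frustration free whenever
$X\ne\emptyset$. The perturbation is an arbitrary self-adjoint $V$ with $\norm{V}_\mu$
small. No symmetry is assumed other than translation invariance.

\subsection{Local indistinguishability on average}

Given $C_0\ge1$, put $\rho(r)=\lceil C_0r^{5/4}\rceil$.

\begin{definition}
The tile set $\cT$ is \emph{balanced}, with constant $C_0$, if $X\ne\emptyset$ and the
following holds for every $r\ge1$. There are an integer $L\le\rho(r)$ and a translation
covariant rule that declares certain $L\times L$ squares of each configuration to be
\emph{$r$-cells}, such that:
\begin{enumerate}
\item[(B1)] The $r$-cells of a configuration are disjoint. Whether a square containing $x$
is an $r$-cell depends only on the configuration in $B_{\rho(r)}(x)$.
\item[(B2)] If $B_{\rho(r)}(x)$ contains no error, then $x$ lies in an $r$-cell.
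\item[(B3)] For each pattern $p\in\cT^{B_r}$, the number of sites $x$ of an $r$-cell at
which the configuration shows $p$ on $B_r(x)$ is the same for all $r$-cells of all
configurations.
\end{enumerate}
\end{definition}

It is essential that the equality in (B3) is exact, and that cells are also defined in
configurations with errors.

\subsection{The main result}

\begin{theorem}[Stability]\label{thm:stability}
Let $\cT$ be balanced with constant $C_0$, and let $0<\mu\le1$. There is
$\ep(C_0,\mu)>0$ such that, for every self-adjoint $V$ with $\norm{V}_\mu\le\ep(C_0,\mu)$,
there is an automorphism $\alpha$ of $\A$ that commutes with translations and has the
following properties.
\begin{enumerate}
\item For local $A$, the distance from $\alpha(A)$ to $\A_{B_r}$ decays faster than any
power of $r$.
\item For every $\xi\in X$, the state $\omega_\xi\circ\alpha$ is a pure ground state of
$h+V$ with gap $1/2$.
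\item The periodic ground states of $h+V$ are exactly the states $\omega_m\circ\alpha$,
with $m$ a periodic probability measure on $X$. Exactly one of them is translation
invariant.
\end{enumerate}
For rational $C_0$ and $\mu$, a rational value of $\ep(C_0,\mu)$ can be computed.
\end{theorem}

\begin{theorem}[Balanced tile sets]\label{thm:tiles}
There is an algorithm that, given a Turing machine $\mathcal M$, produces a balanced tile
set $\cT_{\mathcal M}$ together with its constant $C_0$. If $\mathcal M$ does not halt on
the empty input, no tiling is invariant under a nonzero translation. If it halts, the
tilings are the translates of one periodic configuration.
\end{theorem}

\begin{corollary}[A stable gapped quasicrystal]\label{cor:main}
There is a nearest-neighbor interaction $h$ on $\Z^2$ such that, for each $\mu\in(0,1]$
and all self-adjoint $V$ with $\norm{V}_\mu$ sufficiently small, $h+V$ has no pure
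periodic ground state. Its unique translation invariant ground state is a mixture of
uncountably many pure ground states with gap $1/2$, none of which is invariant under a
nonzero translation.
\end{corollary}

\begin{corollary}[Stable undecidability]\label{cor:undec}
From a Turing machine $\mathcal M$ one can compute a nearest-neighbor interaction $h$ and
a rational $\ep>0$ with the following property. For every self-adjoint $V$ with
$\norm{V}_1\le\ep$, the interaction $h+V$ has a pure ground state with gap $1/2$, and it
has a pure periodic ground state if and only if $\mathcal M$ halts.
\end{corollary}

Both corollaries follow from the theorems. The map $m\mapsto\omega_m\circ\alpha$ is affine
and injective, so $\omega_m\circ\alpha$ is pure only if $m$ is a point mass. If no tiling
has a period, a periodic measure on $X$ has no atoms.

The tile sets are very large, and we make no attempt to optimize them. We do not treat
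positive temperature, or perturbations that are not translation invariant. Corollary
\ref{cor:undec} concerns the nature of a gapped phase and not the existence of the gap.

\section{Stability of spectral gap for balanced tile sets}

Throughout this section $\cT$ is balanced. The usual continuity argument for the gap in
finite volume is not available. A torus need not admit a tiling, and cutting off $V$
destroys the translation invariance on which averaging depends. We therefore use a Newton
iteration on translation invariant interactions.

\subsection{Consequences of balance}

Let $\cP_r$ be the set of patterns on $B_r$ that occur in tilings, and let
$P_r\in\A_{B_r}$ be the projection onto their span.

\begin{lemma}\label{lem:balance}
\begin{enumerate}
\item[(a)] Every $p\in\cP_r$ occurs in every $r$-cell, $|\cP_r|\le\rho(r)^2$, and
\begin{equation}\label{eq:P}
1-P_r\le\sum_{x\in B_{\rho(r)}}T_xh .
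\end{equation}
\item[(b)] There is exactly one translation invariant probability measure $\nu$ on $X$.
\item[(c)] Two distinct tilings differ at infinitely many sites.
\item[(d)] For every self-adjoint diagonal $D\in\A_{B_r}$ there is a self-adjoint diagonal
$g\in\A_{B_{\rho(r)}}$ with $g\simeq D$ and $\norm{g}\le2\norm{D}$, which vanishes on
configurations with no error in $B_{\rho(r)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every tiling is partitioned into $r$-cells. By (B3), the patterns seen at the sites of
any one cell are therefore exactly those in $\cP_r$. A cell has at most $\rho(r)^2$ sites.
If $B_{\rho(r)}$ contains no error, then $0$ lies in a cell, so the pattern on $B_r$
belongs to $\cP_r$. This gives \eqref{eq:P}.

(b) A function $f$ of the pattern on $B_r$ has the same average over all $r$-cells. Its
averages over large squares thus converge to that number, uniformly on $X$. This
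determines $\nu(f)$.

(c) Suppose that tilings $\xi\ne\xi'$ agree outside $B_{r-1}$, and let $p,p'$ be their
patterns on $B_r$. By (a) there is $c>0$ such that, for large $R$, the ball $B_R$ contains
at least $cR^2$ disjoint occurrences of $p$ in $\xi$. Replacing any subset of them by $p'$
creates no error. Hence $|\cP_R|\ge2^{cR^2}$, which contradicts (a).

(d) Let $f=D-\nu(D)$, which sums to zero over every $r$-cell. Let $I$ be the indicator
that $Q=[0,L)^2$ is an $r$-cell. By disjointness, $\sum_{y\in Q}T_{-y}I$ is the indicator
that $0$ lies in an $r$-cell. Set $g=f\cdot(1-\sum_{y\in Q}T_{-y}I)$. Then
\[
f-g=\sum_{y\in Q}f\,T_{-y}I\simeq I\sum_{y\in Q}T_yf=0 .
\]
The other properties of $g$ follow from (B1) and (B2).
\end{proof}

Part (d) already settles the classical problem, even for polynomial decay. Suppose that
$V=\sum_rV_r$ with $V_r\in\A_{B_r}$ diagonal and
$\sum_r(2\rho(r)+1)^2\norm{V_r}\le1/4$. Then every translation invariant measure $m$
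satisfies $m(h+V)-\nu(h+V)\ge m(h)/2$, so $\nu$ is the unique minimizer of the energy.

\subsection{Relative form boundedness}

Call a self-adjoint $Z\in\A_{B_s}$ \emph{confined, with range $s$,} if $ZP_s=0$. Its
\emph{weight} is $\wt(Z)=(2\rho(s)+1)^2\norm{Z}$. An interaction $K$ is in \emph{normal
form} if it is a finite sum
\[
K=h+\sum_jZ_j,\qquad Z_j\text{ confined},\qquad\sum_j\wt(Z_j)\le\tfrac12 .
\]

\begin{lemma}\label{lem:gap}
Let $K$ be in normal form. Then $\omega_\nu(K)=0$, and $\phi(K)\ge\phi(h)/2$ for every
translation invariant state $\phi$. For every $\xi\in X$, inequality \eqref{eq:gap} holds
with $\Phi=K$, $\omega=\omega_\xi$ and $\gamma=1/2$, for all $A\in\Aexp$.
\end{lemma}

\begin{proof}
If $Z$ is confined with range $s$, then \eqref{eq:P} gives
$\pm Z\le\norm{Z}\sum_{x\in B_{\rho(s)}}T_xh$. This proves the bound on $\phi(K)$. Each
$T_xK$ annihilates $\Omega_\xi$, so $\omega_\nu(K)=0$. For local $A$ and
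$\psi=A\Omega_\xi$, it also follows that
\[
-i\,\omega_\xi(A^*\delta_K(A))=\sum_x\langle\psi,(T_xK)\psi\rangle
\ge\frac12\sum_x\langle\psi,(T_xh)\psi\rangle
\ge\frac12\big(\norm{\psi}^2-|\langle\Omega_\xi,\psi\rangle|^2\big).
\]
The last step uses Lemma \ref{lem:balance}(c): every basis vector other than $\Omega_\xi$
has an error. The inequality extends to $\Aexp$ by Lemma \ref{lem:locality}(a).
\end{proof}

The next lemma takes over the role that LTQO has in \cite{BHM,MZ,MN}. For $F\in\A$, let
\[
\eta(F)=\sup_{\xi\in X}\norm{(F-\omega_\xi(F))\Omega_\xi}.
\]

\begin{lemma}\label{lem:split}
Let $F\in\A_{B_s}$ be self-adjoint. Then $F\simeq Z+O$, where $Z$ is confined with range
$\rho(s)$, the operator $O\in\A_{B_s}$ is self-adjoint, $\norm{Z}\le3\norm{F}$, and
$\norm{O}\le3\rho(s)\eta(F)$.
\end{lemma}

\begin{proof}
Put $P=P_s$, $D=\sum_{p\in\cP_s}\langle p,Fp\rangle|p\rangle\langle p|$ and $Y=F-D$. Each
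$p\in\cP_s$ extends to a tiling, so $\norm{Yp}\le\eta(F)$. Estimating the Hilbert--Schmidt
norm gives $\norm{YP}\le|\cP_s|^{1/2}\eta(F)\le\rho(s)\eta(F)$. With $O=YP+PY-PYP$ we have
\[
F=D+(1-P)F(1-P)+O .
\]
Take $g\simeq D$ from Lemma \ref{lem:balance}(d) and set $Z=g+(1-P)F(1-P)$. Both summands
are annihilated by $P_{\rho(s)}$.
\end{proof}

\subsection{The iteration step}

Fix $J=500$, so that $\norm{h}_1+1\le J$.

\begin{proposition}\label{prop:step}
There are constants $C_1\ge2$ and $a$, depending only on $C_0$, with the following
property. Let $K$ be in normal form with $\norm{K}_\mu\le J$, and let $V$ be self-adjoint
with $\norm{V}_\mu\le\ep\le1/2$. Put
\[
n=\lceil\log_2(1/\ep)\rceil,\qquad\mu'=C_1^{-1}(\mu/n^2)^{5/4},\qquad\lambda=(\mu')^{-a},
\]
and assume $\lambda\ep\le1$. Then there are self-adjoint $G,V'\in\Aexp$ and a confined $Z$
such that $\beta=\tau^G_{-1}$ satisfies
\begin{gather}
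\beta(K+V)\simeq K+Z+V',\qquad\norm{Z}_{\mu'}+\wt(Z)\le\lambda\ep,\qquad
\norm{V'}_{\mu'}\le\lambda\ep^2,\notag\\
\norm{\beta^{\pm1}(A)-A}_{\mu'}\le\lambda\ep\norm{A}_\mu\quad\text{for all }A.
\label{eq:close}
\end{gather}
\end{proposition}

\begin{proof}
We take $C_1$ so large that all decay rates and inverse ranges below are at least $\mu'$.
We write $x\lesssim y$ if $x\le(\mu')^{-b}y$ with $b$ depending only on $C_0$. In
particular, constants and powers of $n$ are $\lesssim1$. The exponent $a$ is chosen at the
end to exceed the finitely many exponents $b$ that occur.

\emph{Filtering.} Let $w$ be the $n$-fold convolution of the uniform probability density
on $[-4,4]$. It is supported in $[-4n,4n]$, and $\hat w(E)=(\sin4E/4E)^n$ satisfies
$|\hat w(E)|\le2^{-n}\le\ep$ for $|E|\ge1/2$. Define
\[
F=\int w(t)\,\tau^K_t(V)\,dt,\qquad G=\int w(t)\int_0^t\tau^K_u(V)\,du\,dt .
\]
Then $\delta_K(G)=F-V$. By Lemma \ref{lem:locality}(b) there is a rate $\mu_1$, equal to a
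constant times $\mu/n$, such that $\norm{F}_{\mu_1}+\norm{G}_{\mu_1}\lesssim\ep$. Since
$\lambda\ep\le1$, we have $\norm{G}_{\mu_1}\le1$.

Let $K_\xi$ be the GNS Hamiltonian of $K$ in the state $\omega_\xi$, $\xi\in X$. Then
\[
(F-\omega_\xi(F))\Omega_\xi=\hat w(K_\xi)(V-\omega_\xi(V))\Omega_\xi ,
\]
and the gap from Lemma \ref{lem:gap} gives
\begin{equation}\label{eq:eta}
\eta(F)\le\ep\norm{V}\le\ep^2 .
\end{equation}

\emph{Conjugation.} Let $\beta_u=\tau^G_{-u}$ for $|u|\le1$. From
$\beta_u(A)-A=-\int_0^u\beta_v(\delta_G(A))\,dv$ and the two parts of Lemma
\ref{lem:locality}, we get
\begin{equation}\label{eq:beta}
\norm{\beta_u(A)-A}_{\mu'}\lesssim\ep\norm{A}_{\mu_1}.
\end{equation}
This implies \eqref{eq:close}. By \eqref{eq:swap},
\[
\beta(K)-K=-\int_0^1\beta_u(\delta_G(K))\,du\simeq\int_0^1\beta_u(F-V)\,du .
\]
Therefore $\beta(K+V)\simeq K+F+R$, where
\[
R=\beta(V)-V+\int_0^1\big(\beta_u(F-V)-(F-V)\big)\,du .
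\]
By \eqref{eq:beta}, $\norm{R}_{\mu'}\lesssim\ep^2$.

\emph{Truncation.} Write $F=\sum_rF_r$ with self-adjoint $F_r$, so that the sum in
\eqref{eq:norm} at rate $\mu_1$ is $\lesssim\ep$. Put $s=\lceil2n/\mu_1\rceil$,
$F'=\sum_{r\le s}F_r$ and $F''=F-F'$. Then
$\norm{F''}_{\mu_1/2}\lesssim e^{-n}\ep\le\ep^2$. With \eqref{eq:eta} this gives
$\eta(F')\lesssim\ep^2$. Lemma \ref{lem:split} now yields $F'\simeq Z+O$ with
$\norm{Z}\lesssim\ep$ and $\norm{O}\lesssim\ep^2$.

Since $s$ is at most a constant times $n^2/\mu$, the choice of $C_1$ ensures that
$\rho(s)\le1/\mu'$. Both $Z$ and $O$ are supported in $B_{\rho(s)}$. Hence
$\norm{Z}_{\mu'}+\wt(Z)\lesssim\ep$ and $\norm{O}_{\mu'}\lesssim\ep^2$. Take
$V'=R+F''+O$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stability}}

Let $\ep_0$ be small, and suppose that $\norm{V}_\mu\le\ep_0$. Put
$\ep_k=\ep_0^{(3/2)^k}$ and $\mu_0=\mu$. Define $\mu_{k+1}$ and $\lambda_k$ from
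$(\mu_k,\ep_k)$ as in Proposition \ref{prop:step}. Thus
\[
\log\frac1{\mu_{k+1}}=\frac54\log\frac1{\mu_k}+\frac52\log\lceil\log_2(1/\ep_k)\rceil+\log C_1 .
\]
Solving this recursion gives a constant $C_2$, depending only on $C_0$, with
\begin{equation}\label{eq:rates}
\log\frac1{\mu_{k+1}}\le C_2\Big(\frac54\Big)^k
\Big(\log\frac1\mu+\log\log\frac1{\ep_0}\Big).
\end{equation}
On the other hand, $\log(1/\ep_k)=(3/2)^k\log(1/\ep_0)$. We can therefore fix
$\ep(C_0,\mu)=\ep_0$ so small that
\[
\lambda_k\le\ep_k^{-1/2}\ \text{ for all }k,\qquad\sum_k\ep_k^{1/2}\le\frac12 .
\]
All constants entering this choice are explicit, so $\ep_0$ is computable. By
\eqref{eq:rates}, $\sum_k\mu_{k+1}^{-p}\ep_k^{1/2}<\infty$ for every $p$.

Start from $K_0=h$ and $V_0=V$, and apply Proposition \ref{prop:step} repeatedly. Step $k$
produces $\beta^{(k)}$, $K_{k+1}=K_k+Z_k$ and $V_{k+1}$, with
\[
\norm{Z_k}_{\mu_{k+1}}+\wt(Z_k)\le\ep_k^{1/2},\qquad
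\norm{V_{k+1}}_{\mu_{k+1}}\le\ep_{k+1}.
\]
The rates decrease, so every $K_k$ is in normal form with $\norm{K_k}_{\mu_k}\le J$, and
the iteration continues. With $\alpha_k=\beta^{(k-1)}\circ\dots\circ\beta^{(0)}$ we have
\begin{equation}\label{eq:conj}
\alpha_k(h+V)\simeq K_k+V_k .
\end{equation}

\emph{Proof of (1).} For local $A$, \eqref{eq:close} gives
\[
\norm{\alpha_k(A)}_{\mu_k}\le2\norm{A}_\mu,\qquad
\norm{\alpha_{k+1}(A)-\alpha_k(A)}_{\mu_{k+1}}\le2\ep_k^{1/2}\norm{A}_\mu .
\]
Moreover,
\[
\norm{\alpha_{k+1}^{-1}(A)-\alpha_k^{-1}(A)}=\norm{(\beta^{(k)})^{-1}(A)-A}
\le\ep_k^{1/2}\norm{A}_\mu .
\]
So $\alpha_k$ and $\alpha_k^{-1}$ both converge strongly, and $\alpha=\lim_k\alpha_k$ is an
automorphism that commutes with translations. For $A\in\A_{B_r}$, the distance from
$\alpha(A)$ to $\A_{B_r}$ is at most $2\norm{A}_\mu\sum_k\ep_k^{1/2}e^{-\mu_{k+1}r}$. This
is $O(r^{-p})$ for every $p$.

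\emph{Proof of (2).} Let $A$ be local and $A_k=\alpha_k(A)$. By \eqref{eq:conj},
\[
\omega_\xi\circ\alpha_k\big(A^*\delta_{h+V}(A)\big)
=\omega_\xi\big(A_k^*\delta_{K_k}(A_k)\big)+\omega_\xi\big(A_k^*\delta_{V_k}(A_k)\big).
\]
By Lemma \ref{lem:locality}(a), the last term is $O(\mu_k^{-2}\ep_k)$, which tends to $0$.
Apply Lemma \ref{lem:gap} to the other term and let $k\to\infty$. This gives
\eqref{eq:gap} for $\omega_\xi\circ\alpha$ with $\gamma=1/2$. The state is pure because
$\omega_\xi$ is.

\emph{Proof of (3).} Mixtures of the states in (2) are ground states. For the converse,
first let $\omega=\phi\circ\alpha$ be a translation invariant ground state. It minimizes
the energy density \cite{BKR}. Indeed, consider the channel that replaces the state in a
square $\Lambda$ by the restriction of $\omega_\nu\circ\alpha$. Summing the ground state
inequality over its Kraus operators gives
\[
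|\Lambda|\big(\omega_\nu\circ\alpha(h+V)-\omega(h+V)\big)+o(|\Lambda|)\ge0 .
\]
On the other hand, \eqref{eq:conj} and Lemma \ref{lem:gap} give
\[
\phi\circ\alpha_k(h+V)-\omega_\nu\circ\alpha_k(h+V)\ge\tfrac12\phi(h)-2\ep_k .
\]
Letting $k\to\infty$ and $\Lambda\uparrow\Z^2$, we conclude that $\phi(h)=0$. If $\omega$
is only periodic, apply this to the average of its finitely many translates. In either
case $\phi(T_xh)=0$ for all $x$, so $\phi(P_r)=1$ for all $r$ by \eqref{eq:P}.

For $A\in\A_{B_r}$, the operator $P_{r+1}AP_{r+1}$ is diagonal. Otherwise two distinct
patterns in $\cP_{r+1}$ would agree outside $B_r$. Substituting one for the other in a
tiling would then contradict Lemma \ref{lem:balance}(c). It follows that $\phi=\omega_m$,
where $m$ is the measure on $X$ obtained by restricting $\phi$ to diagonal observables.
This measure is periodic. If $\omega$ is translation invariant, then $m=\nu$ by Lemma
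\ref{lem:balance}(b). \qed

\section{Examples of tile sets satisfying the stability hypothesis}

\subsection{Simulations}

A tile set $\cS$ \emph{simulates} a tile set $\cU$ \emph{with zoom $N$} if there is an
injective map $\sigma$ from $\cU$ to error-free $N\times N$ blocks of $\cS$-tiles, called
\emph{macro-tiles}, such that:
\begin{enumerate}
\item[(S1)] The blocks $\sigma(t)$ and $\sigma(t')$ fit side by side, or one above the
other, exactly when $t$ and $t'$ do.
\item[(S2)] Distinct occurrences of macro-tiles in a configuration never overlap.
\item[(S3)] An error-free rectangle with sides at least $5N$ contains a rectangular array
of macro-tiles that covers all sites at distance more than $2N$ from its complement.
\end{enumerate}
We will alternate two kinds of simulation. The first equalizes the numbers of tiles. The
second compresses a large tile set, and so makes an infinite hierarchy possible.

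\subsection{Simulation with equal tile counts}

\begin{lemma}\label{lem:equal}
Let $\cU$ be a tile set whose colors are strings of $\kappa$ bits, and let
$m=2^{4\kappa}$. There is a tile set $\cS(\cU)$, with colors of $O(\kappa)$ bits, that
simulates $\cU$ with zoom $12m$ and has the following property: each tile of $\cS(\cU)$
occurs equally often in all macro-tiles. Given a membership test for $\cU$, membership in
$\cS(\cU)$ can be decided in time polynomial in $\kappa$.
\end{lemma}

\begin{proof}
Identify quadruples of colors with elements $a\in\Z_m$. Let
$c_L(a),c_R(a),c_B(a),c_T(a)\in\Z_m$ be the left, right, bottom and top colors of $a$,
read as integers. Let $\chi(a)=0$ for $a\in\cU$, and $\chi(a)=1$ otherwise. The idea is to
store $a$ on $m$ parallel wires with values $a,a+1,\dots,a+m-1$, in such a way that no
tile knows which of the wires it is on. The set $\cS(\cU)$ consists of all tiles allowed
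by the following description. Their colors carry only the data mentioned.

\emph{The frame.} Columns are grouped into triples, and triples into strips, which are
numbered cyclically by $i\in\Z_4$. Each tile records the strip number of its column and
the place of that column in its triple. A left or right column of a triple also records
whether it is at the edge of its strip. A middle column records nothing about its position
in the strip. The colors force these labels to be constant along columns and to follow one
another in the correct order. They do not prescribe the number of triples in a strip. Rows
are treated in the same way, with strip numbers $j\in\Z_4$.

A column triple and a row triple meet in a $3\times3$ \emph{unit}. A column strip and a
row strip meet in a \emph{zone} of type $(i,j)$. The zone is \emph{horizontal} if $i+j$ is
even and \emph{vertical} otherwise. The zones with $i,j\in\{0,1,2\}$ are \emph{core} zones.

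\emph{Links.} A horizontal zone has links to the zones above and below it. A vertical zone
has links to the zones on its left and right. A link from a non-core zone to a core zone
is \emph{closed}, and all other links are \emph{open}. To each link we attach a function
$f:\Z_m\to\Z_m$. For links between core zones it is the identity. Five further links have
the functions
\begin{gather*}
(0,2)\to(0,3):\ c_T,\qquad(0,0)\to(0,3):\ c_B,\qquad(2,2)\to(2,3):\ \chi,\\
(2,1)\to(3,1):\ c_R,\qquad(0,1)\to(3,1):\ c_L .
\end{gather*}
All remaining links have $f=0$. Every zone has at least one open incoming link.

\emph{Wires.} We describe a horizontal zone. Vertical zones are obtained by exchanging the
two coordinates. Each middle row of the zone is a \emph{wire}. Its tiles carry a value
$v\in\Z_m$, constant along the wire, and an integer counter $u\in\{0,\dots,m-1\}$. The
counter is $0$ in the first unit of the zone, increases by one from unit to unit, and is
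$m-1$ in the last unit.

Let $f^+$ and $f^-$ be the functions of the links going up and down. The central tile of
each unit shows the \emph{signal} $f^+(v+1)+u$ on its top side, and the signal $f^-(v)+u$
on its bottom side. The tile that receives a signal carries only that signal and the frame
labels. If this tile is at the edge of the zone and the link is open, it repeats the
signal on its opposite side. There the signal must equal the value of the wire of the next
zone that ends at this place. In all other cases the signal goes no further. A wire that
ends at a closed link does not show its value there.

\emph{Macro-tiles.} Put $N=12m$ and consider an error-free rectangle with sides at least
$5N$. Suppose that a column strip had more than $m$ triples in it. Because of the
counters, the strip could not contain a horizontal wire. A vertical zone would then span
almost the full height of the rectangle, which its own counters exclude. The same argument
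applies to row strips. Each complete column strip therefore meets a horizontal zone and
has exactly $m$ triples, and likewise for rows. So the frame has period $N$.

Say that a zone \emph{stores} $a$ if its wires, counted from the bottom or from the left,
have the values $a,a+1,\dots,a+m-1$. A zone with an open incoming link stores some number,
since it receives a signal of the form $\text{const}+u$. If a zone stores $a$, its first
wire has $v=a$ and its last wire has $v+1=a$. An open link with function $f$ then forces
the next zone to store $f(a)$.

Consider an $N\times N$ square of the frame whose eight neighbors lie in the rectangle.
Its nine core zones store the same number $t$. The zone $(2,3)$ stores both $\chi(t)$ and
$0$, so $t\in\cU$. The stored numbers are
\[
\begin{array}{c|cccc}
j=3&c_T(t)&0&0&0\\
j=2&t&t&t&0\\
j=1&t&t&t&c_R(t)\\
j=0&t&t&t&0\\ \hline
&i=0&i=1&i=2&i=3
\end{array}
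\]
They determine all tiles in the square. Conversely, this table defines an error-free block
$\sigma(t)$ for each $t\in\cU$. This proves (S3).

The only data on the top side of $\sigma(t)$ that depend on $t$ are the values $c_T(t)+u$.
They face the signals $c_B(t')+u$ on the bottom side of $\sigma(t')$, and all other data on
these two sides agree. The same holds for the left and right sides, which proves (S1). If
two distinct occurrences of macro-tiles overlapped, one would contain a corner of the
other. The frame labels of a corner tile occur only at that corner, which proves (S2).

\emph{Counting.} It suffices to consider a horizontal zone. A tile on a wire is determined
by its frame labels and by $(u,v)$. The labels do not reveal which wire it is on. For
fixed column, $v$ runs once through $\Z_m$ as the wire varies, whatever number the zone
stores.

A tile that receives a signal is determined by its frame labels and the signal. It lies in
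a middle column, so its labels do not reveal $u$. For fixed row, the signal runs once
through $\Z_m$ as $u$ varies.

All other tiles carry only frame labels. The number of occurrences of each tile in
$\sigma(t)$ is therefore independent of $t$. The statements about the size of the colors
and about membership are clear from the description.
\end{proof}

\subsection{Simulation of a program}

Fix a universal one-tape Turing machine with polynomial overhead. Let $\pi$ be a program,
$N$ an integer and $b=\lceil\log_2N\rceil^2$. Let $\cS_{\pi,N}$ be the set of quadruples
$s$ of $b$-bit colors such that the machine accepts $(\pi,N,s)$ within $N/4$ steps. The
following is the construction of \cite[Section 2]{DRS}. We recall it in order to record the
last assertion.

\begin{lemma}\label{lem:DRS}
There are tile sets $\cT_{\pi,N}$, with colors of $2\lceil\log_2N\rceil+O(1)$ bits, in
which membership can be decided from $(\pi,N)$ in time polynomial in $|\pi|+\log N$. If
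$N$ exceeds a computable bound depending on $|\pi|$, then $\cT_{\pi,N}$ simulates
$\cS_{\pi,N}$ with zoom $N$. The tiles along each side of a macro-tile are determined by
the color of the simulated tile on that side, and the four corner tiles are the same in
all macro-tiles.
\end{lemma}

\begin{proof}
Each tile carries a position $(i,j)\in\Z_N^2$. It is shown on the left and bottom sides,
while the right and top sides show $(i+1,j)$ and $(i,j+1)$. Each side carries a bounded
number of further bits, whose use depends on the position.

On each side of the $N\times N$ square of positions, the middle $b$ tiles show one free
bit each. These bits form the color of the simulated tile. Fixed rectilinear wires, each
with a bounded number of bends, copy the $4b$ bits to the first row of an interior square
of side about $N/4$. The wires leave the boundary at right angles and do not meet it
again. The rest of that first row is prescribed to contain $\pi$ and $N$, followed by
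blanks. The interior square is required to be an accepting space-time diagram of the
universal machine. All unused bits are zero.

The role of a position can be computed from $(i,j,\pi,N)$ in polynomial time, without
running $\pi$. The machine is deterministic, so the four colors of an accepted $s$
determine the block. Properties (S1)--(S3) hold because every tile carries its position.
Boundary tiles carry only their positions and the bits of their own side.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tiles}}

By Kleene's recursion theorem, we can compute from $\mathcal M$ a program $\pi$ that acts
as follows on the input $(N,s)$. It runs $\mathcal M$ for $\lceil\log_2N\rceil$ steps. If
$\mathcal M$ has not halted, it sets $\cU=\cT_{\pi,N+1}$. Otherwise it takes $\cU$ to be
the \emph{trivial} tile set, which has a single tile with all colors zero. It accepts if
and only if $s\in\cS(\cU)$, where the colors are padded to $b$ bits.

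By Lemmas \ref{lem:equal} and \ref{lem:DRS}, the running time is polynomial in
$|\pi|+\log N$. So we can compute $N_0$ such that, for all $N\ge N_0$, Lemma \ref{lem:DRS}
applies and $\cS_{\pi,N}=\cS(\cU)$.

Let $\cT_{\mathcal M}=\cU_0=\cT_{\pi,N_0}$, and let $\cU_{k+1}$ be the set $\cU$ chosen by
$\pi$ for $N=N_0+k$. If $\mathcal M$ halts, stop at the first index $k_*$ for which the
trivial set is chosen. Otherwise put $k_*=\infty$. For $k<k_*$, the set $\cU_k$ simulates
$\cS(\cU_{k+1})$, which in turn simulates $\cU_{k+1}$. The composition $\sigma_k$ sends a
tile of $\cU_{k+1}$ to a block of $\cU_k$-tiles of side
\[
M_k\le C(N_0+k)^{13}.
\]

A \emph{supertile of level $k$} is a block $\sigma_0\circ\dots\circ\sigma_{k-1}(t)$ with
$t\in\cU_k$. Its side is $L_k=M_0\cdots M_{k-1}\ge2^k$. By induction from (S1)--(S3):
\begin{itemize}
\item distinct occurrences of supertiles of the same level are disjoint;
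\item two supertiles fit together exactly when the corresponding tiles do;
\item an error-free square of side at least $20L_k$ is covered by an array of supertiles
of level $k$, apart from a boundary layer of width at most $4L_k$.
\end{itemize}

If $k_*=\infty$, there are arbitrarily large error-free blocks, so $X\ne\emptyset$ by
compactness. A period of a tiling preserves its grid of level $k$. It therefore lies in
$L_k\Z^2$ for all $k$, and is zero. If $k_*<\infty$, there is only one supertile of level
$k_*$, and $X$ consists of the translates of its periodic repetition.

It remains to prove balance. We say that a square pattern occurs \emph{at} the site of its
lower left corner.

\medskip
\noindent\emph{Claim.} Let $z$ be an error-free $2\times2$ block of $\cU_{k+1}$-tiles, and
let $p$ be a $2\times2$ pattern of $\cU_k$-tiles. The number of sites of the lower left
macro-tile of $\sigma_k(z)$ at which $p$ occurs does not depend on $z$.
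\medskip

To see this, consider the block of $\cU_k$-tiles that simulates one tile
$s\in\cS(\cU_{k+1})$, and the $2\times2$ windows at its sites. A window inside the block is
determined by $s$. By Lemma \ref{lem:DRS}, a window that crosses the right or top side is
determined by the color of $s$ on that side, and the window at the upper right corner is
fixed. So the number of occurrences of $p$ in this block is a function of $s$ alone. By
Lemma \ref{lem:equal}, the sum of this function over a macro-tile of $\cS(\cU_{k+1})$ is
constant. This proves the claim.

Given $r\ge1$, let $k$ be the least index with $L_k\ge2r$, and put $j=\min\{k+1,k_*\}$. If
there is no such index, put $j=k_*$. Let $L=L_j$. Consider an occurrence of an error-free
square array of supertiles of level $j$, of the smallest size whose side is at least
$L+2r$. We declare the translate by $(r,r)$ of its lower left supertile to be an $r$-cell.
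The balls $B_r(x)$, with $x$ in the cell, are then the windows of side $2r+1$ at the sites
of that supertile.

The cells are disjoint, and (B1) and (B2) hold as soon as $\rho(r)\ge10(L+r)$. Since
$L_{j-2}<2r$ when $j\ge2$, we have $j=O(\log(2r))$ and
\[
L\le2r\,C^2(N_0+j)^{26}.
\]
So we can compute a constant $C_0$ for which $\rho(r)\ge10(L+r)$ for all $r$.

If $j=k_*$, all the arrays are identical and (B3) is immediate. Otherwise $j=k+1$, and the
array has size $2\times2$. A window of side $2r+1$ at a site of a supertile of level $k$
lies in a $2\times2$ array of such supertiles. The number of occurrences of a given pattern
at the sites of that supertile is thus a function of a $2\times2$ pattern of
$\cU_k$-tiles. By the claim, the sum of this function over a supertile of level $k+1$ is
constant. This is (B3). \qed

\section{Appendix}

\subsection{Locality estimates}

We use the Lieb--Robinson bound in the form of \cite[Theorem 1]{Hastings}. Suppose that an
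interaction $\Psi$ satisfies
\[
\sup_x\sum_{Y\ni x}|Y|\,\norm{\Psi(Y)}\,e^{\kappa\operatorname{diam}Y}\le s .
\]
Then, for $A$ and $B$ supported in disjoint sets $Y_1$ and $Y_2$,
\begin{equation}\label{eq:LR}
\norm{[\tau_t(A),B]}\le2\norm{A}\norm{B}\,|Y_1|\,e^{2s|t|-\kappa d(Y_1,Y_2)} .
\end{equation}
If $\Phi$ is self-adjoint and $\norm{\Phi}_\mu\le J$, the hypothesis holds for the terms
$T_x\Phi_r$ with $\kappa=\mu/2$ and $s=J+1$. This is the reason for the weight in
\eqref{eq:norm}.

\begin{lemma}\label{lem:locality}
There is a numerical constant $C$ such that the following hold for $0<\mu\le1$.
\begin{enumerate}
\item[(a)] $\norm{\delta_\Phi(A)}_{\mu/4}\le C\mu^{-2}\norm{\Phi}_\mu\norm{A}_\mu$.
\item[(b)] Let $\Phi$ be self-adjoint with $\norm{\Phi}_\mu\le J$, let $\theta\ge1$, and
put $\tilde\mu=\mu/((4J+10)\theta)$. Then
$\norm{\tau^\Phi_t(A)}_{\tilde\mu}\le C\tilde\mu^{-6}\norm{A}_\mu$ for $|t|\le\theta$.
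\end{enumerate}
\end{lemma}

\begin{proof}
By linearity we may assume $A\in\A_{B_r}$, and bound the result in terms of
$(2r+1)^4e^{\mu r}\norm{A}$.

(a) We may also assume $\Phi\in\A_{B_s}$. At most $(2r+2s+1)^2$ of the commutators are
nonzero, and they are supported in $B_{r+2s}$. Now use
$2r+4s+1\le2(2r+1)(2s+1)$ and
\[
(2r+2s+1)^2e^{\mu(r+2s)/4}\le C\mu^{-2}e^{\mu(r+s)} .
\]

(b) Let $n=\lceil(4(J+1)\theta+4)/\mu\rceil$, so that $\tilde\mu n\le1$ and
$\tilde\mu\le\mu/2$. Let $A_j$ be the normalized partial trace of $\tau^\Phi_t(A)$ onto
$B_{r+jn}$. Writing the partial trace as an average over unitaries and using
\eqref{eq:LR}, we get
\[
\norm{\tau^\Phi_t(A)-A_j}\le2(2r+1)^2e^{-2j}\norm{A},\qquad j\ge1 .
\]
The decomposition $\tau^\Phi_t(A)=A_1+\sum_{j\ge2}(A_j-A_{j-1})$ then gives
\[
\norm{\tau^\Phi_t(A)}_{\tilde\mu}
\le C(2r+1)^2e^{\tilde\mu r}\norm{A}\sum_{j\ge1}(2r+2jn+1)^4e^{-j}
\le C'n^4(2r+1)^6e^{\tilde\mu r}\norm{A}.
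\]
Finally, $n\le1/\tilde\mu$ and $(2r+1)^2e^{\tilde\mu r}\le C\mu^{-2}e^{\mu r}$.
\end{proof}

\end{document}
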